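# Classification of universal K-matrices and of constant solutions of the reflection equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the universal K-matrices of the quantum group of any symmetrizable Kac–Moody algebra, for any diagram twist. They correspond bijectively to generalized Satake diagrams with explicit parameters. We deduce a classification of quasitriangular coideal subalgebras. For finite-dimensional simple $\mathfrak g$, we also classify the invertible solutions of the reflection equation in every finite-dimensional irreducible representation. This settles the conjecture of Regelskis and Vlaar, including its predicted parameter set.

## 1. Introduction

### 1.1 The problem and previous results

Salmasian, Savage and Shen show that the twisted affinization of a braided category is its free twisted braided module category, and that suitable module functors out of it are cylinder twists [SSS, Cor. 5.3, 5.5]. For a quantum group, a cylinder twist with values in vector spaces is a *universal K-matrix*. Their motivating examples come from quantum symmetric pairs. The basic question is whether there are any others.

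The quantum symmetric pairs of Letzter and Kolb [Le, Ko] have universal K-matrices by work of Bao–Wang [BW] and Balagović–Kolb [BK]. Regelskis–Vlaar [RV] extended the construction to generalized Satake diagrams, and Appel–Vlaar [AV1] extended it to Kac–Moody algebras.

Regelskis and Vlaar conjectured the converse in finite type [RV, Conjecture 1]:

1. Every invertible solution of the reflection equation in the vector representation (the smallest fundamental one in exceptional types) comes from a generalized Satake diagram.
2. So does every quasitriangular coideal subalgebra.

They also predicted which parameters occur.

To my knowledge, the converse was known only where the matrix equation had been solved directly. Mudrov [Mu] treated the vector representation in type A, and Algethami–Mudrov [AM] recently treated its twisted version. Regelskis and Vlaar checked types $B_n,C_n,D_n$ with $n\le4$, and $G_2$. See [RS] for further small cases. The exceptional parameters in the conjecture appear in [BB] and in Schlösser's classification of the characters of a given quantum symmetric pair [Schl].

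### 1.2 Setting

Let $\mathbb F$ be an algebraically closed field of characteristic $0$. Let $q\in\mathbb F$ be transcendental over $\mathbb Q$, with a fixed compatible system of roots.

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix. Let $\mathfrak h$ be a finite-dimensional $\mathbb Q$-vector space with a nondegenerate symmetric form and linearly independent simple roots satisfying $(\alpha_i,\alpha_j)=d_ia_{ij}$, $d_i\in\mathbb Z_{>0}$. Put $q_i=q^{d_i}$. Let $P$ be a lattice spanning $\mathfrak h$ and containing the root lattice $Q$, with $(P,\alpha_i)\subset d_i\mathbb Z$. Let $\tau$ be an isometry of $\mathfrak h$ permuting the simple roots. We assume neither $\tau^2=1$ nor $\tau P=P$.

The quantum group $U$ has generators $E_i,F_i$ and group-like $k_\xi$ ($\xi\in\mathfrak h$). With $k_i=k_{\alpha_i}$,
$$\Delta E_i=E_i\otimes1+k_i\otimes E_i,\qquad \Delta F_i=F_i\otimes k_i^{-1}+1\otimes F_i .$$
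Put $e_i=k_i^{-1}E_i$. Let $\mathcal O$ be the category of direct sums of the simple highest weight modules $V(\lambda)$, $\lambda\in P^+$, and let $v_\lambda$ be the highest weight vector.

Define an automorphism $\psi=\psi_\tau$ by
$$\psi(E_i)=-F_{\tau i},\qquad \psi(F_i)=-E_{\tau i},\qquad \psi(k_\xi)=k_{-\tau\xi}.$$
Let $R$ be the universal R-matrix and $R^\psi=(\psi\otimes1)R$. Subscripts denote tensor legs.

A **universal K-matrix** for $\tau$ is a natural automorphism $K$ of the forgetful functor on $\mathcal O$ whose value on tensor products is
$$\Delta(K)=K_2R^\psi K_1 .\tag{1}$$
This is the convention of [AV1] with trivial Drinfeld twist. Naturality with respect to the braiding gives the **reflection equation**
$$R\,K_2R^\psi K_1=K_1R^\psi_{21}K_2\,R .\tag{2}$$
In finite type these conventions are equivalent to those of [BK, RV, SSS]; see Remark 4.4.

Call $X\subset I$ *compatible* if $\tau^2=1$, $X$ is of finite type, and $\tau\alpha_i=-w_X\alpha_i$ for $i\in X$. Here $w_X$ is the longest element of the Weyl group of $X$. We then put
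$$w=w_X,\qquad\theta=-w\tau,\qquad I_{\rm ns}=\{i:\tau i=i,\ i\perp X\},$$
where $i\perp X$ means $a_{ij}=0$ for all $j\in X$.

A pair $i\notin X$, $j\in X$ is *forbidden* if $\tau i=i$, $a_{ij}=a_{ji}=-1$, and $i,j\perp X\setminus\{j\}$. A **generalized Satake diagram** is a compatible $(X,\tau)$ without forbidden pairs.

Let $U_X$ be the Hopf subalgebra generated by $E_i,F_i$ ($i\in X$) and $k_\xi$ ($\xi\in\mathfrak h^\theta$). Let $T_w$ be Lusztig's braid operator $T''_{w,1}$. For $t\in\operatorname{Hom}(P,\mathbb F^\times)$ put
$$T=g\,T_w,\qquad\text{where } g \text{ acts on weight } \nu \text{ by } t(\nu)q^{(\nu,\theta\nu)/2}.\tag{3}$$

### 1.3 Results

**Theorem A.** *Universal K-matrices exist only if $\tau^2=1$. They are in bijection with the triples $(X,t,s)$ such that:*

* **(a)** *$(X,\tau)$ is a generalized Satake diagram.*
* **(b)** *$t\in\operatorname{Hom}(P,\mathbb F^\times)$ satisfies $t(\alpha_i)=q_i$ for $i\in X$, and $t(\alpha_i)=t(\alpha_{\tau i})$ whenever $i\perp X$ and $a_{i,\tau i}=0$.*
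* **(c)** *$s\in\mathbb F^{I_{\rm ns}}$. Whenever $i,j\in I_{\rm ns}$, $a_{ij}$ is odd and $s_j\ne0$, there is an odd $r$ with $0<r\le-a_{ij}$ and*
$$s_i^2=q_i^2\,(q_i^{r/2}+q_i^{-r/2})^2\,t(\alpha_i).$$

*The K-matrix attached to $(X,t,s)$ is $K=\Upsilon T$, where $\Upsilon=\sum_{\beta\in Q^+}\Upsilon_\beta$, $\Upsilon_\beta\in k_{-\beta}U^+_\beta$, $\Upsilon_0=1$, and $\Upsilon_{\alpha_i}=s_ie_i$ for $i\in I_{\rm ns}$. The recursion (12) below determines $\Upsilon$.*

We set $s_i=0$ for $i\notin I_{\rm ns}$. Say that $K$ *intertwines* $u\in U$ if $Ku=\psi(u)K$. The *entries* of $\mathbb K=R^\psi_{21}K_2R$ are the elements of $U$ obtained by taking a matrix coefficient in its second leg. A right coideal subalgebra is *quasitriangular* if some universal K-matrix intertwines it and it contains the entries of the corresponding $\mathbb K$.

**Theorem B.** *Let $K$ correspond to $(X,t,s)$. The largest right coideal intertwined by $K$ is the algebra $B_K$ generated by $U_X$ and*
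$$B_i=F_i+\gamma_iT_w(E_{\tau i})k_i^{-1}+\sigma_ik_i^{-1}\qquad(i\notin X).$$
*As $(t,s)$ varies, the parameters that occur are exactly those satisfying:*

* *all $\gamma_i$ are nonzero, and $\gamma_i=\gamma_{\tau i}$ if $i\perp X$ and $a_{i,\tau i}=0$;*
* *$\sigma_i=0$ for $i\notin I_{\rm ns}$;*
* *if $i,j\in I_{\rm ns}$, $a_{ij}$ is odd and $\sigma_j\neq0$, then for some odd $r$ with $0<r\le -a_{ij}$,*
$$(q_i-q_i^{-1})^2\sigma_i^2=-(q_i^{r/2}+q_i^{-r/2})^2q_i\gamma_i .$$

*Every quasitriangular coideal subalgebra $B'$ with K-matrix $K$ lies in $B_K$, and generates $B_K$ together with the $k_\xi$, $\xi\in\mathfrak h^\theta$.*

*In finite type, $B'$ and $B_K$ have the same image in every finite-dimensional module. For this it suffices that the entries of $\mathbb K$ lie in the image of $B'$ on each such module.*

This is part 2 of the conjecture, up to the choice of Cartan lattice, with the parameter set predicted in [RV].

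Now let $\mathfrak g$ be finite-dimensional and simple, let $P$ be its weight lattice, and let $V=V(\lambda)$ with $\lambda\ne0$. The group $\Gamma$ of diagram automorphisms fixing $\lambda$ acts on $V$ by $\pi(uv_\lambda)=\pi(u)v_\lambda$.

**Theorem C.** *The solutions $K\in GL(V)$ of (2) are exactly the nonzero multiples of the matrices $K'_V\,\pi$, where $\pi\in\Gamma$ and $K'$ is a universal K-matrix for $\tau\pi^{-1}$.*

This is part 1 of the conjecture, for all irreducible representations. The factor $\pi$ is an evident symmetry of (2) and has to be included. Among the modules in the conjecture it occurs only in type D.

Theorems A and B include quantum affine algebras. I do not classify matrix solutions with a spectral parameter.

**Sources of ideas.** The shape $K=\Upsilon T$ comes from [BW, BK, AV1]; here it is derived from (1). Using the entries of $\mathbb K$ goes back to Sklyanin and Noumi; see [KS]. For the previously constructed K-matrices, the maximality in Theorem B is due to Appel–Vlaar [AV2], by another method. Section 3 was guided by the relation between spherical conjugacy classes and Bruhat cells [Lu]. Recursion (10) resembles that of [ABRR], and Section 5 uses obstruction theory in Drinfeld's style. Step 1 of Section 7 adapts the observation of [SSS, Props. 6.2, 6.4] that one invertible dot satisfying the reflection equation determines the dot on the dual object.

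## 2. Standard facts

We have $R=\kappa\Theta$, where $\kappa$ acts on $M_\mu\otimes N_\nu$ by $q^{(\mu,\nu)}$ and
$$\Theta=\sum_{\mu\in Q^+}\Theta_\mu,\qquad\Theta_\mu\in U^-_{-\mu}\otimes U^+_\mu,\qquad\Theta_0=1,\qquad\Theta_{\alpha_i}=(q_i-q_i^{-1})F_i\otimes E_i .$$
It satisfies $R\Delta=\Delta^{\rm op}R$, $(\Delta\otimes1)R=R_{13}R_{23}$, $(1\otimes\Delta)R=R_{13}R_{12}$ and $(\psi\otimes\psi)R=R_{21}$. Since $\psi$ reverses the coproduct,
$$(\Delta\otimes1)R^\psi=R^\psi_{23}R^\psi_{13},\qquad(1\otimes\Delta)R^\psi=R^\psi_{13}R^\psi_{12}.\tag{4}$$

Write $\Theta=\sum x\otimes y$, and let $f$ be a functional supported on weight $\mu$. Then
$$R^\psi(m\otimes v_\nu)=k_{-\tau\nu}m\otimes v_\nu,\qquad (1\otimes f)R^\psi_{21}(m\otimes n)=k_{-\tau^{-1}\mu}\sum f(\psi(x)n)\,ym .\tag{5}$$
Define the entry $b(f,n)\in U$ by $b(f,n)m=(1\otimes f)\mathbb K(m\otimes n)$. The sums involved are finite. Equation (2) says $K_1\mathbb K=(\psi\otimes1)(\mathbb K)K_1$. Hence **$K$ intertwines every entry**.

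We use the following known facts.

**(F1)** [Lus] The category $\mathcal O$ is closed under tensor products and has the classical characters. The algebra $U^{\otimes n}$ acts faithfully on $n$-fold tensor products. For a weight vector $m\in M$ and sufficiently dominant $\lambda$, the module $V(\lambda)\otimes M$ has a highest weight vector whose $v_\lambda$-component is $v_\lambda\otimes m$.

**(F2)** [Kac, Prop. 11.4] Weights $a,b$ of $V(\lambda)$ satisfy $(a,b)\le(\lambda,\lambda)$. Equality holds only if $a=b\in W\lambda$, where $W$ is the Weyl group.

**(F3)** A linear map between integrable $U_q(\mathfrak{sl}_2)$-modules that commutes with $E$ and $k$ also commutes with $F$. Indeed, in a finite-dimensional Hom module, a weight zero vector killed by $E$ is invariant.

**(F4)** [Lus, §5.3, Ch. 37–39], [BK, §3] Let $X$ be compatible. The operator $T_w$ maps weight $\nu$ to $w\nu$ and commutes with $U_X$-linear maps. Conjugation by it is an automorphism of $U$, with $T_w(k_\xi)=k_{w\xi}$ and
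$$T_w(E_i)=-F_{\tau i}k_{\tau i},\qquad T_w(F_i)=-k_{\tau i}^{-1}E_{\tau i}\qquad(i\in X).$$
Moreover $\Delta(T_w)=(T_w\otimes T_w)\Theta_X$, where $\Theta_X=\sum_{\mu\in Q_X^+}\Theta_\mu$ and $Q_X=\sum_{i\in X}\mathbb Z\alpha_i$.

For the last fact, let $H=\bigoplus H_\beta$ be the algebra generated by the $e_i$, so $H_\beta=k_{-\beta}U_\beta^+$. Let $H^+$ be its augmentation ideal. For $x\in H_\beta$ and $y\in H$ put
$$x\boxtimes y=x\otimes yk_{-\beta}.$$
Then $H\boxtimes H$ is a subalgebra of $U\otimes U$, and $\Delta e_i=e_i\boxtimes1+1\boxtimes e_i$. Identifying $H\boxtimes H$ with $H\otimes H$ makes $H$ a coalgebra.

Let $\partial_ix\boxtimes e_i$ be the component of $\Delta x$ in $H\boxtimes e_i$. Then $\partial_ie_j=\delta_{ij}$ and
$$\partial_i(xy)=\partial_i(x)y+q^{-(\alpha_i,\beta)}x\,\partial_i(y)\qquad(x\in H_\beta).$$
For a word $\mathbf i=i_1\cdots i_n$ put $\varphi_{\mathbf i}=\varepsilon\,\partial_{i_1}\cdots\partial_{i_n}$, where $\varepsilon$ is the counit. Thus $\varphi_{\mathbf{ij}}=(\varphi_{\mathbf i}\otimes\varphi_{\mathbf j})\Delta$.

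**(F5)** [Lus, §1.2, §33.1] The $\varphi_{\mathbf i}$ span the graded dual of $H$. Their linear relations form the ideal of the free algebra generated by the Serre elements
$$S_{ij}=\sum_{r=0}^m(-1)^r\begin{bmatrix}m\\r\end{bmatrix}_{q_i}i^{\,m-r}j\,i^{\,r},\qquad i\neq j,\quad m=1-a_{ij}.$$

## 3. A K-matrix determines a diagram

Let $K$ be a universal K-matrix, and put $u_\lambda=Kv_\lambda$.

**Lemma 3.1.** *There is $w\in W$ such that $u_\lambda$ has weight $w\lambda$ for every $\lambda\in P^+$.*

*Proof.* Put $u=u_\lambda$. Applying (2) to $v_\lambda\otimes v_\lambda$ gives
$$R(k_{-\tau\lambda}u\otimes u)=q^{(\lambda,\lambda)}\,u\otimes k_{-\tau\lambda}u .$$
Among the weights occurring in $u$ that maximize $(\tau\lambda,\cdot)$, choose $a$ maximal in the dominance order. Since $\tau\lambda$ is dominant, $a$ is maximal among all weights of $u$.

Let $b$ be any weight of $u$, and compare the components of weight $a$ in the first factor and $b$ in the second. Only $\Theta_0$ contributes, so
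$$(a,b)-(\lambda,\lambda)=(\tau\lambda,a-b)\ge0 .$$
By (F2), $b=a\in W\lambda$.

By (1) and (5), $K(v_\lambda\otimes v_\nu)$ is a multiple of $u_\lambda\otimes u_\nu$. Hence $\operatorname{wt}u_\lambda+\operatorname{wt}u_\nu=w(\lambda+\nu)$ for some $w$. We have $w^{-1}\operatorname{wt}u_\lambda\le\lambda$ and $w^{-1}\operatorname{wt}u_\nu\le\nu$, so both are equalities. Fixing a strictly dominant $\nu$ shows that $w$ is independent of $\lambda$. ∎

**Proposition 3.2.** *We have $\tau^2=1$ and $w=w_X$ for a compatible $X$, and $K$ intertwines $U_X$.*

*Proof.* Put $\theta=-\tau^{-1}w$.

*The Cartan part.* Take $f$ dual to $u_\lambda$. By (5), $b(f,v_\lambda)=k_{\lambda+\theta\lambda}$, so $K$ intertwines this element. Applying the intertwining relation to $v_\nu$ gives $(\nu,\theta\lambda)=(\theta\nu,\lambda)$. Thus $\theta$ is a self-adjoint isometry, and $\theta^2=1$.

To intertwine $k_\xi$ means that $(\nu,\xi)=-(\nu',\tau\xi)$ whenever $K$ has a nonzero component from weight $\nu$ to weight $\nu'$. This condition is linear in $\xi$. Hence $K$ intertwines $k_\xi$ for every $\xi\in\mathfrak h^\theta$.

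*The set $X$.* Let $X=\{i:\theta\alpha_i>0\}$, and note that $\theta\alpha_i=-w^{-1}\alpha_{\tau i}$. Let $i\in X$, and let $\lambda$ be strictly dominant. Then $(w\lambda,\alpha_{\tau i})<0$, so $E_{\tau i}u_\lambda\ne0$. Choose $f$ supported on the weight of this vector and nonzero on it. By (5), $b(f,v_\lambda)$ is a nonzero multiple of $k_{\lambda+\theta\lambda}e_i$. So $K$ intertwines $e_i$.

Consequently $K$ maps $\ker E_i\cap\operatorname{im}E_i^n$ onto $\ker F_{\tau i}\cap\operatorname{im}F_{\tau i}^n$. The vector $v_\nu$ lies in the first space exactly when $d_in\le(\nu,\alpha_i)$. The vector $u_\nu$ lies in the second exactly when $d_in\le-(w\nu,\alpha_{\tau i})=(\nu,\theta\alpha_i)$. Therefore $\theta\alpha_i=\alpha_i$. So $K$ intertwines $k_i$ and $E_i$, and by (F3) also $F_i$.

*The element $w$.* For $i\in X$ we now have $w\alpha_i=-\alpha_{\tau i}$. Thus $w$ inverts every positive real root supported on $X$, and $X$ is of finite type.

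For $j\notin X$, the root $-\theta\alpha_j$ is positive and not supported on $X$. Hence $-w_X\theta=w_X\tau^{-1}w$ sends every simple root to a positive root. The element $\tau w_X\tau^{-1}w\in W$ does the same, so it equals $1$.

Therefore $-w_X\theta=\tau^{-1}$, and $\tau^{-1}\alpha_i=-w_X\alpha_i$ for $i\in X$. In particular $\tau X=X$. So $\tau$ commutes with $w_X$, $w=w_X$, and $\tau^{-2}=\theta^2=1$. ∎

## 4. The normal form

Fix a compatible $X$ and a character $t$ with $t(\alpha_i)=q_i$ for $i\in X$. Define $T$ by (3). Put $R_X=\kappa\Theta_X$ and
$$\Lambda=\{\beta\in Q^+:\theta\beta=-\beta\}.$$
Any $\beta$ with $\theta\beta=-\beta$ is orthogonal to $\mathfrak h^\theta\supset Q_X$, and hence satisfies $w\beta=\tau\beta=\beta$. In particular, $\alpha_i\in\Lambda$ exactly when $i\in I_{\rm ns}$.

**Lemma 4.1.** *The operator $T$ intertwines $U_X$, and $\Delta(T)=T_2R_X^\psi T_1$.*

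*Proof.* For $y\in U$ of weight $\mu$,
$$gyg^{-1}=t(\mu)q^{(\mu,\theta\mu)/2}\,y\,k_{\theta\mu}.\tag{6}$$
Together with (F4), this gives the first claim.

Let $\kappa_\theta$ act on $M_\mu\otimes N_\nu$ by $q^{(\mu,\theta\nu)}$. Then $\Delta(g)=(g\otimes g)\kappa_\theta$, so $\Delta(T)=(T\otimes T)\kappa_\theta\Theta_X$ by (F4). By the first claim, $T_1^{-1}R^\psi_XT_1=\kappa_\theta\Theta_X$. ∎

**Lemma 4.2.** *The operator $\Xi=T_2R^\psi T_1\,\Delta(T)^{-1}$ commutes with $\Delta(U_X)$. It equals $1$ plus a series of terms in $H^+\boxtimes H^+$ whose total weights lie in $\Lambda$.*

*Proof.* For $x\in U_X$, both $T_2R^\psi T_1$ and $\Delta(T)$ conjugate $\Delta(x)$ to $\Delta(\psi x)$. This gives the first claim.

Put $\Theta'=\Theta\Theta_X^{-1}$ and $\Theta''=\Theta_X^{-1}\Theta=R_X^{-1}R$. The latter commutes with $\Delta(U_X)$, hence with $\Delta(T_w)=(T_w\otimes T_w)\Theta_X$. On homogeneous components this says
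$$(T_w\otimes T_w)(\Theta'_\mu)=\Theta''_{w\mu}.\tag{7}$$
Write $\Theta'_\mu=\sum x\otimes y$ with the $x$ linearly independent. Then (7) gives $T_w(y)\in U^+_{w\mu}$.

By Lemma 4.1, $\Xi=T_2\,(\psi\otimes1)(\kappa\Theta'\kappa^{-1})\,T_2^{-1}$. Also $\kappa(x\otimes y)\kappa^{-1}=xk_\mu\otimes k_{-\mu}y$. Using (6), we obtain
$$\Xi=\sum_\mu t(w\mu)q^{(\mu,\theta\mu)/2}\sum\ \psi(x)k_{-\tau\mu}\ \boxtimes\ k_{-w\mu}T_w(y).\tag{8}$$
The term indexed by $\mu$ lies in $H_{\tau\mu}\boxtimes H_{w\mu}$, and $\theta$ negates $\tau\mu+w\mu$. ∎

Let $z$ be an operator on a module $M$ that commutes with $U_X$. Its weight components $z_\beta$ also commute with $U_X$, and vanish unless $\theta\beta=-\beta$. Write $z\boxtimes1=\sum z_\beta\otimes k_{-\beta}$. We have $T_2R^\psi=\Xi\,T_2R_X^\psi$ and $T_2R_X^\psi z_1=(z\boxtimes1)T_2R_X^\psi$. Hence, on $M\otimes N$,
$$T_2R^\psi z_1T_1=\Xi\,(z\boxtimes1)\,\Delta(T).\tag{9}$$

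In particular, if a natural operator $\Upsilon$ commutes with $U_X$, then $\Upsilon T$ satisfies (1) if and only if
$$\Delta(\Upsilon)=(1\otimes\Upsilon)\,\Xi\,(\Upsilon\boxtimes1).\tag{$*$}$$

**Proposition 4.3.** *Every universal K-matrix is uniquely of the form $\Upsilon T$, with $X,t$ as above and $\Upsilon=1+\sum_{0\ne\beta\in\Lambda}\Upsilon_\beta$, $\Upsilon_\beta\in H_\beta$. The operator $\Upsilon$ commutes with $U_X$.*

*Proof. Choice of $t$.* Take $X$ from Proposition 3.2. Choose any $t_0$ with $t_0(\alpha_i)=q_i$ on $X$, and let $T^0$ be the resulting operator.

By Lemma 3.1, $Kv_\lambda=c(\lambda)T^0v_\lambda$ for a nonzero scalar $c(\lambda)$. Both operators intertwine $U_X$, so $K=c(\lambda)T^0$ on $U_Xv_\lambda$. On $U_Xv_\lambda\otimes U_Xv_\nu$ we have $R^\psi=R_X^\psi$, and hence $\Delta(K)=c(\lambda)c(\nu)\Delta(T^0)$.

This space contains a highest weight vector of weight $\lambda+\nu$. If $\lambda,\nu$ are strictly dominant, it also contains one of weight $\lambda+\nu-\alpha_i$ for each $i\in X$. So $c$ extends to a character of $P$ that is trivial on $Q_X$.

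Put $t=ct_0$ and $\Upsilon=KT^{-1}$. Then $\Upsilon$ commutes with $U_X$, fixes all highest weight vectors, and satisfies $(*)$.

*Triangularity.* Apply $R\Delta(\Upsilon)=\Delta^{\rm op}(\Upsilon)R$ to $v_\lambda\otimes m$. Expand both sides by $(*)$ and take the coefficient of $v_\lambda$.

The left side gives $k_\lambda\Upsilon m$. On the right side, $R(v_\lambda\otimes m)$ is $v_\lambda\otimes k_\lambda m$ plus terms with second factor in $H^+k_\lambda m$. The second legs of $\Xi_{21}-1$ also lie in $H^+$. So the right side gives $\sum_\beta q^{-(\lambda,\beta)}\Upsilon_\beta k_\lambda m$ plus terms containing a factor from $H^+$. Comparing weights, we obtain
$$\big(q^{(\lambda,\beta)}-q^{-(\lambda,\beta)}\big)\Upsilon_\beta=\sum_{\beta'<\beta}\ \sum h\,\Upsilon_{\beta'}\,h' .\tag{10}$$
Here each inner sum is finite, and $h,h'\in H$ do not depend on the module.

For any weight vector $m$, the space $Hm$ is finite-dimensional. So only finitely many $\Upsilon_\beta$ are nonzero on it. By (10), a minimal such $\beta$ satisfies $(\lambda,\beta)=0$ for all $\lambda\in P^+$, and so $\beta=0$. Hence $\Upsilon_\beta=0$ unless $\beta\in\Lambda$.

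The weight zero part of $(*)$ is now $\Delta(\Upsilon_0)=\Upsilon_0\otimes\Upsilon_0$. This operator fixes the highest weight vectors of (F1), so $\Upsilon_0=1$. Induction in (10), with $\lambda$ strictly dominant, gives $\Upsilon_\beta\in H_\beta$.

*Uniqueness.* Any such factorization has $Kv_\lambda=Tv_\lambda$, because $\Lambda\cap Q_X=\{0\}$. This determines $X$ and $t$. ∎

**Remark 4.4 (conventions).** For semisimple $\mathfrak g$, let $\mathbf T$ be the operator (3) for $X=I$ and the opposition involution $\tau_0$. By Lemma 4.1, it implements $\psi_{\tau_0}$ on all of $U$, and $\Delta(\mathbf T)=R_{21}(\mathbf T\otimes\mathbf T)$.

Put $\mathcal K=\mathbf TK$ and $\phi=\tau_0\tau$. Then (1) and (2) become
$$\Delta(\mathcal K)=R_{21}\mathcal K_2R^\phi\mathcal K_1,\qquad R_{21}\mathcal K_2R^\phi\mathcal K_1=\mathcal K_1R^\phi_{21}\mathcal K_2R .$$
These are the equations of [BK, RV, SSS]. Intertwining becomes $\mathcal Ku=\phi(u)\mathcal K$, and the span of the entries is unchanged.

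## 5. Proof of Theorem A

Keep $X$ and $t$ as in Section 4. It remains to find the solutions of $(*)$ of the form in Proposition 4.3.

### 5.1 Reduction to the Serre elements

Put $\delta x=\Delta x-x\boxtimes1-1\boxtimes x$. In weight $\beta\neq0$, equation $(*)$ reads
$$\delta\Upsilon_\beta=Z_\beta,\tag{11}$$
where $Z_\beta\in H^+\boxtimes H^+$ depends only on the components of $\Upsilon$ of smaller height.

We have $Z_\beta=0$ for $\beta\notin\Lambda$. In height one there is no condition, and $\Upsilon_{\alpha_i}=s_ie_i$ for $i\in I_{\rm ns}$. In larger heights $\delta$ is injective, by (F5). So $s$ determines $\Upsilon$.

Suppose that the components of height less than $n$, where $n\ge2$, have been constructed, satisfy (11), and commute with $U_X$. Let $\beta\in\Lambda$ have height $n$.

**Lemma 5.1.** *The element $Z_\beta$ commutes with $\Delta(U_X)$, and $(\delta\otimes1)Z_\beta=(1\otimes\delta)Z_\beta$.*

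*Proof.* Let $\Upsilon^\circ$ be the sum of the known components. Put $L=\Upsilon^\circ T$ and $\Phi=L_2R^\psi L_1-\Delta(L)$. By (9), $\Phi=d\,\Delta(T)$ with
$$d=(1\otimes\Upsilon^\circ)\,\Xi\,(\Upsilon^\circ\boxtimes1)-\Delta(\Upsilon^\circ).$$
Every factor here commutes with $\Delta(U_X)$. Moreover $d$ has no terms of height less than $n$, and $d_\beta=Z_\beta$. This proves the first claim.

Coassociativity and (4) give
$$(\Delta\otimes1)\Phi+L_3R^\psi_{23}R^\psi_{13}\Phi_{12}=(1\otimes\Delta)\Phi+\Phi_{23}R^\psi_{13}R^\psi_{12}L_1 .$$
Apply (9) with $z=d$ in the second term and with $z=\Upsilon^\circ$ in the fourth. Cancel $(\Delta\otimes1)\Delta(T)$ on the right and take weight $\beta$. The result is
$$(\Delta\otimes1)Z_\beta+Z_\beta\otimes k_{-\beta}=(1\otimes\Delta)Z_\beta+1\otimes Z_\beta ,$$
which is the second claim. ∎

Define a functional $\ell$ on words of weight $\beta$ by
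$$\ell(\mathbf{ij})=(\varphi_{\mathbf i}\otimes\varphi_{\mathbf j})(Z_\beta),\qquad \mathbf i,\mathbf j\text{ nonempty}.$$
By Lemma 5.1, this does not depend on where the word is cut. It kills $\mathbf iS_{ij}\mathbf j$ whenever $\mathbf i$ or $\mathbf j$ is nonempty, since we can cut outside $S_{ij}$. By (F5):

> Equation (11) has a solution in $H_\beta$ if and only if $\ell(S_{ij})=0$ for every Serre element of weight $\beta$.

Such a solution automatically commutes with $U_X$. Indeed, it commutes with $k_\xi$ for $\xi\in\mathfrak h^\theta$. For $j\in X$, we have $(\beta,\alpha_j)=0$, so $\delta[e_j,\Upsilon_\beta]=[\Delta e_j,Z_\beta]=0$. Thus $[e_j,\Upsilon_\beta]=0$, and (F3) gives $[F_j,\Upsilon_\beta]=0$.

Hence the numbers $\ell(S_{ij})$, for Serre elements with weight in $\Lambda$, are the only obstructions.

To compute them, let $Y_i\boxtimes e_i$ be the component of $\Xi$ in $H\boxtimes e_i$. By (7) and (8), $Y_i=0$ for $i\in X$, and otherwise
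$$Y_i=(q_i-q_i^{-1})\,t(w\alpha_i)\,q^{(\alpha_i,\theta\alpha_i)/2}\,\psi\big(T_w^{-1}(F_i)\big)\,k_{\theta\alpha_i}.$$
For $i\perp X$ this becomes
$$Y_i=c_ie_{\tau i},\qquad c_i=-q_i^2(q_i-q_i^{-1})\,q^{-(\alpha_i,\alpha_{\tau i})/2}\,t(\alpha_i).$$
The component of $(*)$ in $H\boxtimes e_i$ is
$$\partial_i\Upsilon=(s_i+Y_i)\Upsilon .\tag{12}$$

Define operators on $H$ by
$$D_ix=\partial_ix+q^{-(\alpha_i,\mu)}x\,(s_i+Y_i)\qquad(x\in H_\mu).$$
Cut a word before its last letter, and use (12) in heights less than $n$ together with the Leibniz rule. This gives
$$\ell(i_1\cdots i_n)=\varepsilon(D_{i_1}\cdots D_{i_n}1).\tag{13}$$

### 5.2 The three obstructions

Suppose that $\beta=(1-a_{ij})\alpha_i+\alpha_j$ lies in $\Lambda$. This means that $\beta\perp Q_X$ and $\tau\beta=\beta$.

Since $(\beta,\alpha_i)=d_i(2-a_{ij})>0$, we have $i\notin X$. If $j\in X$, then $(\beta,\alpha_j)=0$ forces $a_{ij}=a_{ji}=-1$, and $(i,j)$ is a forbidden pair. If $j\notin X$, then $i,j\perp X$, and either $\tau i=j$ with $a_{ij}=0$, or $i,j\in I_{\rm ns}$. Conversely, $\beta\in\Lambda$ in all three cases.

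**Case 1: a forbidden pair.** Here $s_i=s_j=Y_j=0$. The element $Y_i$ is a nonzero multiple of $Y=e_ie_j-q_i^{\pm1}e_je_i$, for one choice of sign. By (13), $\ell(S_{ij})$ is a nonzero multiple of
$$\partial_j\partial_iY-(q_i+q_i^{-1})\,\partial_i\partial_jY=(1-q_i^{1\pm1})-(q_i+q_i^{-1})(q_i-q_i^{\pm1}).$$
For either sign, exactly one of the two terms vanishes. So the obstruction is nonzero. This gives condition (a).

**Case 2: $j=\tau i$, $a_{ij}=0$, $i\perp X$.** Here $\ell(S_{ij})=c_j-c_i$. This vanishes exactly when $t(\alpha_i)=t(\alpha_j)$, which gives condition (b).

**Case 3: $i,j\in I_{\rm ns}$.** In this case only, write $q,e,\partial,s,c$ for $q_i,e_i,\partial_i,s_i,c_i$. Put $a=-a_{ij}$, $m=a+1$ and $p=q^{-2}$.

On $\mathbb F[[e]]$ define $(Nf)(e)=f(qe)$. We have
$$\partial f=\frac{f(e)-f(pe)}{(1-p)e}.$$
In (13) the operator $D_j$ occurs once, so terms containing $e_j$ do not contribute. We may therefore replace $D_j$ by $s_jN^a$.

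Let $y\in1+e\mathbb F[[e]]$ solve $\partial y=(s+ce)y$, and put $h=y(e)/y(q^ae)$. As operators, $D_i=y^{-1}\circ\partial\circ y$ and $y\circ N^a\circ y^{-1}=hN^a$. For any series $f$ and integer $b$,
$$\partial\circ fN^b-q^b\,fN^b\circ\partial=(\partial f)\,N^{b-2}.$$
Apply this successively with $b=a,a-2,\dots,-a$, starting from $f=h$. Gauss's binomial formula then gives
$$\ell(S_{ij})=s_j\,(\partial^mh)(0).$$

Choose $A,B\in\mathbb F$ with
$$A+B=(1-p)s,\qquad AB=-(1-p)c=q^2(1-p)^2t(\alpha_i).$$
Then $y(pe)=(1-Ae)(1-Be)\,y(e)$. Write $(z;p)_k=\prod_{l=0}^{k-1}(1-zp^l)$. By the $q$-binomial theorem,
$$h=\Big(\sum_k\frac{(q^a;p)_k}{(p;p)_k}A^ke^k\Big)\Big(\sum_k\frac{(q^a;p)_k}{(p;p)_k}B^ke^k\Big).$$
For $0\le k\le m$ we have
$$(q^a;p)_k(q^a;p)_{m-k}=(-1)^{m-k}q^{k(m-k)}\prod_{l=0}^a(1-q^{a-2l}),$$
$$\frac{(p;p)_m}{(p;p)_k(p;p)_{m-k}}=q^{-k(m-k)}\begin{bmatrix}m\\k\end{bmatrix}_q .$$
Since $\partial^me^m=(p;p)_m/(1-p)^m$, Gauss's formula yields
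$$\ell(S_{ij})=\frac{s_j}{(1-p)^m}\prod_{l=0}^a(1-q^{a-2l})(A-q^{a-2l}B).$$

This vanishes if $a$ is even or $s_j=0$. Otherwise it vanishes exactly when $(A+B)^2=(q^{r/2}+q^{-r/2})^2AB$ for some odd $r$ with $0<r\le a$. That is condition (c).

Thus $(*)$ has a solution with the prescribed $s$ if and only if (a)–(c) hold. The solution is unique, and it is invertible because $\Upsilon_0=1$. With Propositions 3.2 and 4.3, this proves Theorem A. ∎

## 6. Proof of Theorem B

Put
$$C=\{u\in U: K_1\Delta(u)=(\psi\otimes1)(\Delta u)\,K_1\}.$$
This is a subalgebra, and it is the largest right coideal intertwined by $K$. It contains $U_X$. It also contains all entries, since $(\Delta\otimes1)\mathbb K=R^\psi_{32}\mathbb K_{13}R_{23}$.

**Step 1: the generators.** Fix a strictly dominant $\lambda$. Put $v=v_\lambda$ and $n=(\lambda,\alpha_i)/d_i$. Let $f$ be supported on weight $w\lambda$, with $f(Tv)=1$. We have
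$$R(m\otimes F_iv)=k_{\lambda-\alpha_i}m\otimes F_iv+(q_i^n-q_i^{-n})\,k_\lambda F_im\otimes v .$$

Let $i\notin X$ and $0\ne\beta\in\Lambda$. The vector $\Upsilon_\beta TF_iv$ lies in $U_Xv$, for weight reasons. It is killed by all $F_j$ with $j\in X$. So it is a multiple of $Tv$, and it vanishes unless $\beta=w\alpha_i$, that is, $\beta=\alpha_i$. Hence
$$KF_iv=TF_iv+s_ie_iTF_iv .$$

The functional $f$ kills the image of $E_j$ for $j\in X$. So in (5) we may replace $\Theta=\Theta_X\Theta''$ by $\Theta''$. By (7),
$$\Theta''_{w\alpha_{\tau i}}=(q_i-q_i^{-1})\,T_w(F_{\tau i})\otimes T_w(E_{\tau i}).$$
Therefore
$$b(f,F_iv)=(q_i^n-q_i^{-n})\,k_{\lambda+\theta\lambda}\,B_i,\tag{14}$$
where $B_i$ has the stated form, with
$$\gamma_i=\frac{q^{-(\lambda,w\alpha_{\tau i})}}{[n]_{q_i}}\,f\big(\psi(T_w(F_{\tau i}))\,TF_iv\big),\qquad\sigma_i=\frac{s_i\,f(e_iTF_iv)}{q_i^n-q_i^{-n}} .$$
For $i\in X$, the vector $KF_iv$ has weight greater than $w\lambda$, and (14) holds with $B_i:=F_i$. Thus every $B_i$ lies in $C$.

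**Step 2: the parameters.** Let $i\notin X$. If $\gamma_i=0$, then $KB_iv=\psi(B_i)Kv$ would give $KF_iv\in\mathbb FKv$. This is impossible, so $\gamma_i\ne0$.

By (3), $\gamma_i=\gamma_i^0/t(\alpha_i)$ with $\gamma_i^0$ independent of $t$ and $s$. For $i\perp X$, the operator $T_w$ commutes with $F_i$ and $F_{\tau i}$, and direct evaluation gives
$$\gamma_i=-\frac{q^{-(\alpha_i,\alpha_{\tau i})/2}}{t(\alpha_i)},\qquad\sigma_i=\frac{s_i}{(q_i^2-1)\,t(\alpha_i)} .$$
Every character of $Q$ extends to $P$. So conditions (b) and (c) translate exactly into the list in Theorem B.

**Step 3: $C=B_K$.** Let $U^{\ge0}$ be generated by the $E_i$ and all $k_\xi$. Choose words $J$ such that the monomials $F_J$ form a basis of $U^-$. Since $B_i\in F_i+U^{\ge0}$, we have $U=\bigoplus_JU^{\ge0}B_J$.

Let $u=\sum u_JB_J\in C$, and choose $J$ of maximal length with $u_J\ne0$. Define a functional on $U$ by $\eta(xF_{J'})=\varepsilon(x)\delta_{JJ'}$ for $x\in U^{\ge0}$. Since $\Delta B_i\in1\otimes F_i+U\otimes U^{\ge0}$, we get
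$$u_J=(1\otimes\eta)\Delta(u)\in C .$$
Subtracting $u_JB_J$ and repeating, we see that it suffices to prove $C\cap U^{\ge0}\subset U_X$.

By the coideal property, $C\cap U^{\ge0}$ is spanned by elements $u=xk_\xi\in C$ with $0\ne x\in U^+$. Grade operators by giving $\alpha_i$ degree $0$ for $i\in X$ and degree $1$ otherwise. Then $K^{\pm1}$ has only components of nonnegative degree, and its degree zero part is $T^{\pm1}$.

Hence $\psi(u)=KuK^{-1}$ has no components of negative degree. This forces $x\in U_X$. In degree zero we then obtain $\psi(x)k_{-\tau\xi}=\psi(x)k_{w\xi}$, so $\theta\xi=\xi$. Thus $C=B_K$.

**Step 4: quasitriangular subalgebras.** Any $B'$ as in the theorem lies in $C=B_K$. By Section 3 and (14), it contains the $k_{\lambda+\theta\lambda}$ for $\lambda\in P^+$. For strictly dominant $\lambda$, it also contains $k_{\lambda+\theta\lambda}e_i$ ($i\in X$) and $k_{\lambda+\theta\lambda}B_i$ ($i\in I$). These elements and the $k_\xi$, $\xi\in\mathfrak h^\theta$, generate $B_K$.

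On a finite-dimensional module, each such $k_\xi$ is a polynomial in the $k_{\lambda+\theta\lambda}$. This proves the last assertion. ∎

## 7. Proof of Theorem C

Let $c$ be the braiding on $V\otimes V$. Equation (2) says that $c$ commutes with $K_2R^\psi K_1$.

For $\pi\in\Gamma$ put $\psi'=\psi_{\tau\pi^{-1}}$. Since $(\pi\otimes\pi)R=R$, any operator $L$ satisfies
$$(L\pi)_2\,R^\psi\,(L\pi)_1=L_2R^{\psi'}L_1\,(\pi\otimes\pi).\tag{15}$$
As $c$ commutes with $\pi\otimes\pi$, the matrices in Theorem C solve (2).

For the converse, enlarge $\mathfrak h$ by an orthogonal line $\mathbb Q\zeta$, with $(\zeta,\zeta)=1$ and $\zeta$ fixed by diagram automorphisms. Regard $V$ as $V(\lambda+\zeta)$ for the enlarged $U$. This only rescales $R$ and $R^\psi$ on $V\otimes V$, so (2) is unchanged.

A *tensor word* is a tensor product of copies of $V$ and $V^*$. The group $\Gamma$ acts on each tensor word. Let $\mathcal T$ be the linear monoidal category on tensor words generated by $c^{\pm1}$ and the four evaluation and coevaluation maps.

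**Lemma 7.1.** *The morphisms of $\mathcal T$ are exactly the $\Gamma$-equivariant $U$-linear maps between tensor words.*

*Proof.* The generators are such maps.

Everything is defined over $\mathbb Q(q^{1/d})$ for some $d$. Over the local ring at $q^{1/d}=1$, the module $V$ has its usual $\Gamma$-stable lattice. This lattice reduces to the classical module $\overline V$, which we complexify. To reduce a space of maps, take its lattice-preserving elements modulo the maximal ideal. This preserves dimension.

Equivariant $U$-linear maps reduce to maps commuting with $\mathfrak g$, with $\Gamma$, and with the scalar group $\mathbb C^\times\subset GL(\overline V)$. By a dimension count, it suffices to show that the reduction of $\mathcal T$ contains all these classical maps.

That reduction is closed under composition and tensor product. It contains the flip and the classical duality maps. It also contains the Casimir tensor $\Omega$ of $\mathfrak g$, because $(c^2-1)/(q-1)$ reduces to $2(\Omega+1)$. These maps generate a category $\mathcal S$. It is closed under adjoints for a Hermitian form on $\overline V$ invariant under the compact form of $\mathfrak g$.

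Schrijver [Schr] proves that every nondegenerate, contraction-closed, graded $*$-subalgebra of the mixed tensor algebra is the invariant algebra of a subgroup of the unitary group. Hence $\mathcal S$ consists of all intertwiners of some unitary subgroup $G_0\subset GL(\overline V)$.

Each element of $G_0$ preserves $\Omega$. It therefore normalizes the image of $\mathfrak g$, which is the span of the legs of $\Omega$. The induced automorphism of $\mathfrak g$ fixes the isomorphism class of $\overline V$. By Schur's lemma, $G_0\subset\mathbb C^\times G\,\Gamma$, where $G\subset GL(\overline V)$ is the connected group integrating $\mathfrak g$. So $\mathcal S$ contains all the required maps. ∎

Now let $K\in GL(V)$ solve (2).

**Step 1: extension to tensor words.** Consider pairs $(M,L)$ of a finite-dimensional module and a linear endomorphism. Morphisms of pairs are $U$-linear maps commuting with the endomorphisms. By (4), the rule
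$$(M,L)\otimes(N,L')=(M\otimes N,\ L'_2R^\psi L_1)$$
makes pairs into a monoidal category. By (2), $c$ is an automorphism of $(V,K)^{\otimes2}$.

Let $\mathrm{ev}:V\otimes V^*\to\mathbb F$ be the $U$-linear evaluation, and let $z_0\in V^*\otimes V$ be the matching invariant vector. Since $K$ and $R^\psi$ are invertible, there is a unique $K^*\in\operatorname{End}V^*$ with
$$\mathrm{ev}\circ K^*_2R^\psi K_1=\mathrm{ev}.$$
Tensoring $(V,K)$ and $(V^*,K^*)$ defines an operator $K_M$ on every tensor word $M$.

Put $z=K_{V^*\otimes V}z_0$. Since $z_0$ is invariant, $K_{V\otimes V^*\otimes V}(v\otimes z_0)=Kv\otimes z$. Since $\mathrm{ev}\otimes1$ is a morphism of pairs, $(\mathrm{ev}\otimes1)(Kv\otimes z)=Kv$ for all $v$. Hence $z=z_0$, and the coevaluation is a morphism of pairs.

Bending $c$ with these two duality maps gives a crossing $V\otimes V^*\to V^*\otimes V$. This is an invertible morphism of pairs, so its inverse is also a morphism of pairs. Composing that inverse with $\mathrm{ev}$ and $z_0$ gives nonzero multiples of the other two duality maps.

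In particular, $K_2R^\psi K_1^*$ preserves the nondegenerate pairing $V^*\otimes V\to\mathbb F$, so $K^*$ is invertible. Thus the operators $K_M$ are invertible and commute with every morphism of $\mathcal T$.

**Step 2: removing $\Gamma$.** Let $M^0$ be the space of $U$-invariants of a tensor word $M$. By Lemma 7.1, the operators $K_M$ preserve these spaces and commute with all $\Gamma$-maps between them. By the double centralizer theorem, they act on any finite collection of these spaces as one element of $\mathbb F\Gamma$.

The functions $\pi\mapsto f(\pi a)$, for $a\in M^0$ and $f\in(M^0)^*$, span a unital subalgebra of $\mathbb F^\Gamma$. By the previous paragraph, sending such a function to $f(K_Ma)$ is well defined. This map is multiplicative, since $K_{M\otimes N}(a\otimes b)=K_Ma\otimes K_Nb$ for invariant $a,b$.

Every character of a unital subalgebra of $\mathbb F^\Gamma$ is evaluation at a point. So there is $\pi\in\Gamma$ with $K_M=\pi$ on every $M^0$.

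Put $K'_M=K_M\pi^{-1}$. By the computation (15), this family satisfies (1) for $\psi'$. It fixes all invariant vectors and commutes with $\mathcal T$. Every $U$-linear map between tensor words is obtained by tensoring with an invariant vector and applying evaluations. Using the category of pairs for $\psi'$, we conclude that $K'$ commutes with every such map.

**Step 3: universality.** Put $P'=Q+\mathbb Z(\lambda+\zeta)$. The connected reductive group with character lattice $P'$ acts faithfully on $\overline V$. So, by (F1), every $V(\mu)$ with $\mu\in P'$ dominant is a summand of a tensor word. Therefore $K'$ extends uniquely to a universal K-matrix for the lattice $P'$ and the twist $\tau\pi^{-1}$.

By Theorem A it corresponds to a triple $(X,t,s)$. Extend $t$ from $P'$ to $P\oplus\mathbb Z\zeta$. Conditions (a)–(c) are unaffected, so $K'$ extends to this larger lattice. Its restriction to modules with weights in $P$ is a universal K-matrix of $U_q(\mathfrak g)$.

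Finally, $V(\lambda+\zeta)=V(\lambda)\otimes V(\zeta)$, where $V(\zeta)$ is one-dimensional, and $R^{\psi'}$ is the identity on this tensor product. By (1), $K\pi^{-1}=K'_{V(\lambda+\zeta)}$ is a nonzero multiple of $K'_{V(\lambda)}$. ∎

## References

* [ABRR] D. Arnaudon, E. Buffenoir, E. Ragoucy, Ph. Roche, *Universal solutions of quantum dynamical Yang–Baxter equations*, Lett. Math. Phys. 44 (1998).
* [AM] D. Algethami, A. Mudrov, *Graded twisted reflection matrices of GL-type*, arXiv:2610.02463.
* [AV1] A. Appel, B. Vlaar, *Universal K-matrices for quantum Kac–Moody algebras*, Represent. Theory 26 (2022).
* [AV2] A. Appel, B. Vlaar, *Tensor K-matrices for quantum symmetric pairs*, Comm. Math. Phys. 406 (2025).
* [BB] P. Baseilhac, S. Belliard, *Generalized q-Onsager algebras and boundary affine Toda field theories*, Lett. Math. Phys. 93 (2010).
* [BK] M. Balagović, S. Kolb, *Universal K-matrix for quantum symmetric pairs*, J. Reine Angew. Math. 747 (2019).
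* [BW] H. Bao, W. Wang, *A new approach to Kazhdan–Lusztig theory of type B via quantum symmetric pairs*, Astérisque 402 (2018).
* [Kac] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.
* [Ko] S. Kolb, *Quantum symmetric Kac–Moody pairs*, Adv. Math. 267 (2014).
* [KS] S. Kolb, J. Stokman, *Reflection equation algebras, coideal subalgebras, and their centres*, Selecta Math. 15 (2009).
* [Le] G. Letzter, *Symmetric pairs for quantized enveloping algebras*, J. Algebra 220 (1999).
* [Lu] J.-H. Lu, *On a dimension formula for twisted spherical conjugacy classes in semisimple algebraic groups*, arXiv:1001.4001.
* [Lus] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.
* [Mu] A. Mudrov, *Characters of $U_q(\mathfrak{gl}(n))$-reflection equation algebra*, Lett. Math. Phys. 60 (2002).
* [RS] E. Ryzhkin, V. Stukopin, *Orthosymplectic K-matrices in small dimensions*, arXiv:2611.28767.
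* [RV] V. Regelskis, B. Vlaar, *Quasitriangular coideal subalgebras of $U_q(\mathfrak g)$ in terms of generalized Satake diagrams*, Bull. London Math. Soc. 52 (2020); arXiv:1807.02388.
* [Schl] P. Schlösser, *Characters of quantum symmetric pairs*, arXiv:2608.25613.
* [Schr] A. Schrijver, *Tensor subalgebras and first fundamental theorems in invariant theory*, J. Algebra 319 (2008).
* [SSS] H. Salmasian, A. Savage, Y. Shen, *Affinizations and braided module categories*, arXiv:2610.39456.
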